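\documentclass[12pt,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label={(\arabic*)}}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sm}{\smallsetminus}
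\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\bar}{\overline}

\begin{document}

\title[Product replacement and rank]{Product replacement graphs and the ranks of composition factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group whose nonabelian composition factors have rank at most $r$.
Adapting the certificates with which Eberhard bounded diameters of classical groups, we prove that all generating $k$-tuples of $G$ are Nielsen equivalent once $k \ge d(G) + C\log(r+1)$, where $C$ is an absolute constant.
The error term does not depend on the order of $G$, on the fields involved, or on the number of composition factors.
In particular Wiegold's conjecture holds for a simple group of rank $r$ whenever $k \ge C \log(r+1)$.

The main new ingredient is that an absolutely irreducible $n$-dimensional representation of a free group, over any field, stays absolutely irreducible on some free factor of rank $O(\log n)$. This bound is sharp up to the constant.
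\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is Wiegold's conjecture on generating tuples of finite simple groups, together with its extension to all finite groups.
Let $d(G)$ be the least number of generators of a finite group $G$.
The \emph{product replacement graph} $\Gamma_k(G)$ has as vertices the generating $k$-tuples $(g_1,\dots,g_k)$ of $G$, and an edge replaces some $g_i$ by $g_ig_j^{\pm1}$ or $g_j^{\pm1}g_i$, where $j \ne i$.
If we also allow entries to be permuted and inverted, the components are called \emph{Nielsen classes}. They are the orbits of $\Aut(F_k)$ on the epimorphisms from the free group $F_k$ to $G$.
Wiegold's conjecture, in its strong form, says that $\Gamma_k(G)$ is connected if $G$ is simple and $k \ge 3$.
Pak asked whether $\Gamma_k(G)$ is connected for every finite $G$ and every $k > d(G)$.
See \cite{Pak,Lub} for surveys.

Dunwoody \cite{Dun} proved that $k > d(G)$ suffices for soluble groups.
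Wiegold's conjecture was proved by Gilman \cite{Gil} for $\PSL_2(p)$, by Evans \cite{Eva} for $\PSL_2(2^f)$ and the Suzuki groups, and by Garion \cite{Gar} for $\PSL_2(q)$ when $k \ge 4$.
The result closest to ours is the following.

\begin{theorem}[Avni--Garion \cite{AGa}]
There is a function $c$ such that $\Gamma_k(G)$ is connected whenever $G$ is a finite simple group of Lie type of rank $r$ and $k \ge c(r)$.
\end{theorem}

For groups of large rank, and for general finite groups, the standard sufficient condition is $k \ge d(G) + m(G)$, where $m(G)$ is the largest size of an irredundant generating set (see \cite{Pak}).
Bounds of this kind also underlie the recent work \cite{CDM,CV} on compact groups.
Whiston \cite{Whi} showed that $m(A_n) = n-2$, and Harper \cite{Har} showed that
\[
  r + \omega(f) \le m(G) \le 10^5(r+\omega(f))^{10}
\]
for $G$ simple of Lie type of rank $r$ over $\F_{p^f}$, where $\omega(f)$ counts the prime divisors of $f$.
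Thus this condition is at best linear in the rank, and it depends on the field.

Define the \emph{rank} of a nonabelian finite simple group to be its untwisted Lie rank if it has Lie type, $n$ if it is $A_n$, and $1$ otherwise.
Our main result is as follows.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property.
Let $r \ge 1$ and let $G$ be a finite group whose nonabelian composition factors have rank at most $r$.
Then $\Gamma_k(G)$ is connected for all
\[
  k \ge d(G) + C\log(r+1).
\]
\end{theorem}

Finite simple groups are $2$-generated, so after enlarging $C$ we get the first part of the next corollary.
The second part follows by passing to finite quotients, and is available because our bound does not involve $|G|$.

\begin{corollary}\leavevmode
\begin{enumerate}
\item If $G$ is a finite simple group of rank $r$ then $\Gamma_k(G)$ is connected for all $k \ge C\log(r+1)$.
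\item Let $G$ be a topologically $d$-generated profinite group whose nonabelian composition factors have rank at most $r$, and let $k \ge d + C\log(r+1)$. Then every $\Aut(F_k)$-orbit in the space of topologically generating $k$-tuples of $G$ is dense.
\end{enumerate}
\end{corollary}

We do not prove Wiegold's conjecture in full.
What (1) shows is that a counterexample with $k$ generators must have rank exponential in $k$.
The same then holds for a nonabelian finite simple characteristic quotient of $F_k$ (cf.~\cite{CLT}).

The plan of the proof comes from Eberhard's work \cite{Ebe} on Babai's diameter conjecture for generating sets containing a transvection.
His key idea is to extract from the generators a small \emph{certificate}, which excludes the unwanted cases of a classification theorem for all its overgroups simultaneously.
To reach the correct field he climbs a tower of subfields, discarding old generators as he goes so that their number stays bounded.
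We do both things with Nielsen moves in place of short words.

In \cite{Ebe} the certificate is read off from the transvection graph, and irreducibility takes at least $n$ generators.
We have no transvections and can afford only $O(\log n)$ generators.
The following theorem fills the gap. Unlike Theorem~\ref{thm:main}, it is independent of the classification of finite simple groups.

\begin{theorem}\label{thm:linear}
Let $F$ be a free group of finite rank acting absolutely irreducibly on a vector space of dimension $n$ over any field.
Then some free factor of $F$ of rank at most $C\log(2n)$ acts absolutely irreducibly.
\end{theorem}

This is sharp up to the constant: in the faithful irreducible representation of an extraspecial group $2^{1+2j}$, which has degree $2^j$, no subgroup with fewer than $2j$ generators is irreducible.
So our method cannot remove the logarithm from Theorem~\ref{thm:main}.

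Theorem~\ref{thm:linear} also bears on the question of Platonov and Potapchik \cite{PP} whether a representation $F_k \to \GL_n(\mathbf C)$ that is unipotent on primitive elements has unipotent image.
Avni and Gelander \cite{AGe} recently proved this for $n \le k+3$.
We obtain an exponential range, in every characteristic.

\begin{corollary}\label{cor:PP}
Let $K$ be a field and let $k > C\log(2n)$.
If a homomorphism $F_k \to \GL_n(K)$ sends every primitive element to a unipotent matrix, then its image is unipotent.
\end{corollary}

Several other ingredients have precedents.
The induction along a chief series is Dunwoody's.
The use of the Larsen--Pink theorem in bounded rank follows Avni and Garion.
Classical groups are recognized from small tensor powers in the work of Guralnick and Tiep \cite{GT} on Larsen's conjecture.
The analogue of Theorem~\ref{thm:linear} for transitivity of permutation groups can be proved with the random subproducts of \cite{BCFLS}.
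Finally, Wagner \cite{FWag} showed that a subspace almost invariant under a whole group is near an invariant one. The point of our Proposition~\ref{prop:almost} is that only primitive elements need to be tested.

\section{Partial bases}

Let $F$ be a free group of rank $k$.
A \emph{partial basis} is a subset $B$ of a free basis of $F$, and its \emph{corank} is $k - |B|$.
To handle chief factors that are not simple, we work relative to a subgroup $E \le F$ of finite index.
For simple groups and for Theorem~\ref{thm:linear} one can take $E = F$.
All implied constants are absolute. In particular none depends on the index of $E$.

Call a partial basis $B$ \emph{admissible} if $E\gen B = F$. In this case put
\[
  E_B = E \cap \gen B, \qquad
  \cP(B) = \{x \in E \sm B : B \cup \{x\} \text{ is a partial basis}\}.
\]
We abbreviate $B \cup \{x\}$ to $B + x$.
If $A \subseteq B$ are admissible then $E_A \le E_B$ and $\cP(B) \subseteq \cP(A)$.

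\begin{lemma}\label{lem:basic}
Let $B$ be admissible of positive corank. Then
\begin{enumerate}
\item $\cP(B)$ is nonempty and $\cP(B)E_B = \cP(B)$,
\item $E_B \subseteq \cP(B)^{-1}\cP(B)$,
\item $\cP(B)$ generates $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $Y \supseteq B$ is a basis, $y \in Y \sm B$, and $u,v \in \gen B$, then replacing $y$ by $uyv$ gives another basis. Hence $\cP(B)E_B = \cP(B)$.

Choose a right transversal for $E$ in $F$ that lies in $\gen B$ and contains $1$.
By Schreier's lemma $E$ is generated by the elements $ty(t')^{-1}$, where $y \in Y$, $t$ is in the transversal, and $t'$ represents $Ety$.
Such an element lies in $E_B$ if $y \in B$ and in $\cP(B)$ otherwise.
In particular there is some $x \in \cP(B)$, which completes (1).
Writing $u = x^{-1}(xu)$ gives (2), and (3) follows.
\end{proof}

We say that a property can be \emph{achieved at cost $t$} if every admissible $A$ of corank at least $t$ lies in an admissible $B$ that has the property and satisfies $|B \sm A| \le t$.
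The properties we consider persist when $B$ is enlarged, so they can be achieved one after another, and the costs add.

\section{Some fixed-point results}

We need two facts about a complete CAT(0) space \cite[II.2.4, II.2.7, II.2.8]{BH}.
First, if every element of a group of isometries moves a point $a$ by at most $s$, then the circumcentre of the orbit of $a$ is a fixed point within distance $s$ of $a$.
Second, a nonempty closed convex set has a unique point $b$ nearest to $a$, and every point $b'$ of the set satisfies
\begin{equation}\label{eq:proj}
  d(b,b')^2 \le d(a,b')^2 - d(a,b)^2.
\end{equation}

\begin{lemma}\label{lem:halving}
Let $E$ act isometrically on a complete CAT(0) space and let $A$ be admissible of corank at least $65$.
Suppose $d(a,xa) \le s$ for all $x \in \cP(A)$.
Then there are an admissible $B \supseteq A$ with $|B \sm A| \le 63$ and a point $b$ such that
\[
  d(a,b) \le 2s, \qquad d(b,xb) \le s/2 \quad (x \in \cP(B)).
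\]
\end{lemma}
\begin{proof}
Let $B \supseteq A$ be any partial basis of positive corank.
By Lemma~\ref{lem:basic}(2), every element of $E_B$ moves $a$ by at most $2s$.
So the fixed-point set of $E_B$, which is closed and convex, comes within $2s$ of $a$.
Let $a_B$ be its nearest point to $a$, and let $\rho(B) = d(a,a_B)^2 \in [0,4s^2]$.

Start with $B = A$, and replace $B$ by $B+x$ for as long as there is some $x \in \cP(B)$ with $\rho(B+x) > \rho(B) + s^2/16$.
This happens at most $63$ times, so all the sets involved have positive corank.
For the final $B$ let $b = a_B$.
If $x \in \cP(B)$ then $a_{B+x}$ is fixed by $E_B$, so \eqref{eq:proj} gives $d(b,a_{B+x}) \le s/4$.
Since $x$ fixes $a_{B+x}$, we get $d(b,xb) \le s/2$.
\end{proof}

We apply this to a space of filtrations.
Let $M$ be a vector space of finite dimension $D$.
A basis $e_1,\dots,e_D$ and real \emph{weights} $\alpha_1,\dots,\alpha_D$ define a filtration $a = (a_\lambda)_{\lambda \in \mathbf R}$, where $a_\lambda$ is spanned by the $e_i$ with $\alpha_i \ge \lambda$.
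Any two such filtrations can be defined using a common basis, say with weights $\alpha_i$ and $\beta_i$, and we set
\[
  d(a,b)^2 = \sum_{i=1}^D (\alpha_i - \beta_i)^2.
\]
The resulting metric space is the product of a line with the Euclidean cone over the spherical building of $\SL(M)$.
It is therefore complete and CAT(0) \cite[I.5.9, II.3.14, II.10A.4], and $\GL(M)$ acts on it isometrically.

A subspace $W \le M$ gives a filtration $a^W$, with weight $1$ on a basis of $W$ and weight $0$ on the remaining basis vectors. Then $d(a^W,a^{W'})^2 = \delta(W,W')$, where
\[
  \delta(W,W') = \dim(W+W') - \dim(W \cap W')
\]
is the usual metric on subspaces.

\begin{proposition}\label{prop:almost}
There is an absolute constant $C_1$ such that the following holds.
Let $M$ be an $E$-module of dimension $D$ and let $A$ be admissible of corank at least $C_1\log(2D)$.
If $W \le M$ is a subspace with $\delta(W,xW) \le e$ for all $x \in \cP(A)$, then there is an $E$-submodule $U$ with $\delta(W,U) \le 144e$.
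\end{proposition}
\begin{proof}
We may assume $e \le D$.
Let $\eta = 1/(3D+3)$ and choose $t = O(\log 2D)$ with $2^{-t}\sqrt D < \eta$.
Apply Lemma~\ref{lem:halving} $t$ times, starting from $a^W$ and $s = \sqrt e$.
We obtain an admissible $B$ of positive corank and a filtration $b$ with
\[
  d(a^W,b) \le 4\sqrt e, \qquad d(b,xb) < \eta \quad (x \in \cP(B)).
\]

As $b$ has at most $D$ weights, some open subinterval of $[1/3,2/3]$ of length $\eta$ contains none of them.
Let $\lambda$ be its midpoint and let $U = b_\lambda$.
Take $x \in \cP(B)$ and a common basis for $b$ and $xb$.
The two weights of a basis vector both avoid our interval and differ by less than $\eta$, so they lie on the same side of $\lambda$.
Thus $xU = U$, and $U$ is a submodule by Lemma~\ref{lem:basic}(3).

In a common basis for $a^W$ and $b$, each vector that lies in exactly one of $W$ and $U$ contributes at least $1/9$ to $d(a^W,b)^2$.
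Hence $\delta(W,U) \le 9 \cdot 16e$.
\end{proof}

The set $B$ does not appear in the conclusion. The same spare generators can therefore serve in every application of the proposition.

\section{Irreducibility}

If a group $H$ acts on a vector space $V$ over $K$, we write $K[H]$ for the span of its image in $\End(V)$.
Absolute irreducibility means that $K[H] = \End(V)$.

\begin{proposition}\label{prop:irred}
Let $V$ be an absolutely irreducible $E$-module of dimension $n$.
At cost $O(\log 2n)$ we can achieve that $E_B$ acts absolutely irreducibly.
\end{proposition}
\begin{proof}
Let $B$ be admissible of corank at least $C_1\log(2n^2)$. Put $W = K[E_B]$, $w = \dim W$, and
\[
  e = \max_{x \in \cP(B)} \dim K[E_{B+x}] - w.
\]
We claim that
\begin{equation}\label{eq:growth}
  \min(w, n^2-w) \le 864e.
\end{equation}
Granting this, we adjoin a maximizing $x$ and repeat.
Then $w$ grows geometrically until it reaches $n^2/2$, after which $n^2-w$ decays geometrically, so $O(\log 2n)$ steps suffice.

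For $x \in \cP(B)$ the algebra $K[E_{B+x}]$ contains $W$, $xW$, and $Wx^{-1}$.
Hence $\delta(W,xW) \le 2e$ and $\delta(W,Wx^{-1}) \le 2e$.
Apply Proposition~\ref{prop:almost} to the left and right actions of $E$ on $\End(V)$.
Since $K[E] = \End(V)$, we get a left ideal $I$ and a right ideal $J$, each within distance $288e$ of $W$.

We have $I = \Hom(V/Y,V)$ and $J = \Hom(V,Y')$ for some subspaces $Y,Y'$.
Let $i = \dim V/Y$ and $j = \dim Y'$.
Then $I$, $J$, and $I \cap J$ have dimensions $ni$, $nj$, and $ij$, so
\[
  576e \ge \delta(I,J) = i(n-j) + j(n-i) \ge \min(ni, n^2-ni).
\]
Together with $|w - ni| \le 288e$, this proves \eqref{eq:growth}.
\end{proof}

Theorem~\ref{thm:linear} is the case $E = F$, $A = \emptyset$. (If the rank of $F$ is less than the cost, take $F$ itself.)

\begin{proof}[Proof of Corollary~\ref{cor:PP}]
We may assume $K$ is algebraically closed, and we must show that every composition factor $V$ is trivial.
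By Theorem~\ref{thm:linear} there is a partial basis $B$ of positive corank with $K[\gen B] = \End(V)$.
Let $B+x$ be a larger partial basis.
For every $u \in \gen B$ the element $xu$ is primitive, so it has trace $\dim V$.
Hence $\operatorname{tr}(x(u-1)v) = 0$ for all $u,v \in \gen B$, and so $u$ acts trivially on $V$.
Therefore $\dim V = 1$, and the generators of $F_k$ act trivially because they are unipotent.
\end{proof}

\begin{corollary}\label{cor:lattice}
Let $M$ be an $E$-module of dimension $D$ and composition length $\ell$ over an algebraically closed field.
At cost $O(\ell\log 2D + \ell^2)$ we can achieve that $E_B$ and $E$ have the same invariant subspaces in $M$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:irred} to each composition factor.
For the resulting $B$, the $E_B \times E_B$-module $\End(M) = M \otimes M^*$ has length $\ell^2$, and $K[E_{B'}]$ is a submodule for every $B' \supseteq B$.
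While $K[E_{B'}] \ne K[E]$, Lemma~\ref{lem:basic}(3) lets us enlarge it by adjoining one element to $B'$.
After at most $\ell^2$ steps we have $K[E_{B'}] = K[E]$.
\end{proof}

\section{Certification}

In this section $G$ is a finite quasisimple group, $\phi : E \to G$ is an epimorphism, and $H_B = \phi(E_B)$.
Our goal is to achieve $H_B = G$.
We will often use the following consequence of Lemma~\ref{lem:basic}(3): if $B$ has positive corank, no proper subgroup of $G$ contains $\phi(\cP(B))$.

Write $H^{(\infty)}$ for the last term of the derived series of $H$, and $P(S)$ for the least index of a proper subgroup of $S$. For $H \le G$ let
\[
  \cS(H) = \{L^{(\infty)} : H \le L \le G\}.
\]
We call $H$ a \emph{certificate} if every $S \in \cS(H)$ is quasisimple and satisfies
\begin{equation}\label{eq:cert}
  \#\{S' \in \cS(H) : |S'| \le |S|\} < P(S).
\end{equation}

To check \eqref{eq:cert} we use the theorem of Landazuri and Seitz \cite{LS}.
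If $T$ is simple of Lie type of rank $r$ over $\F_q$, it implies that a nontrivial irreducible projective representation of $T$ in nondefining characteristic has degree at least $q^{c'r}$, where $c'>0$ is absolute.
As $|\Aut T| \le q^{O(r^2)}$, the degree is at least
\begin{equation}\label{eq:LS}
  \exp\bigl(c\sqrt{\log|\Aut T|}\bigr)
\end{equation}
for an absolute $c>0$.
Considering complex permutation modules, we see that \eqref{eq:LS} is also a lower bound for $P(S)$ when $S$ is quasisimple and $S/Z(S) \cong T$. In particular
\begin{equation}\label{eq:index}
  P(S) > 6\log_2|S|
\end{equation}
for all sufficiently large quasisimple groups $S$ of Lie type.

\subsection{Subfield subgroups}

In practice $\cS(H)$ consists essentially of subfield subgroups, and it may contain arbitrarily long chains.
Nevertheless a single further generator is enough.
This is our version of the tower argument in \cite[Section~6.4]{Ebe}.

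\begin{proposition}\label{prop:recycle}
Let $B$ be admissible of corank at least $2$, and suppose $H_B$ is a certificate.
Then $H_{B+x} = G$ for some $x \in \cP(B)$.
\end{proposition}
\begin{proof}
Let $\cS = \cS(H_B)$.
If $S' \in \cS$ then $H_B \le N_G(S')$, so $N_G(S')^{(\infty)}$ is a quasisimple group having $S'$ as a normal subgroup, and therefore equals $S'$.
Consequently, if $S \in \cS$ normalizes $S'$ then $S \le S'$.

Choose $x \in \cP(B)$ so that $S = H_{B+x}^{(\infty)}$ has the greatest possible order, and suppose $S \ne G$.
Then $N_G(S) \ne G$, so there is some $y \in \cP(B+x)$ with $\phi(y) \notin N_G(S)$.
For each $S' \in \cS$ with $|S'| \le |S|$, consider
\[
  \{s \in S : \phi(y)s \in N_G(S')\}.
\]
If $S' = S$ this set is empty.
Otherwise $S$ does not normalize $S'$, and the set is empty or a coset of the proper subgroup $N_S(S')$.
By \eqref{eq:cert} some $s \in S$ lies in none of these sets.

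Write $s = \phi(u)$ with $u \in E_{B+x}$.
Then $x' = yu \in \cP(B+x) \subseteq \cP(B)$.
The element $\phi(x')$ normalizes $H_{B+x'}^{(\infty)} \in \cS$, so this group has order greater than $|S|$.
This contradicts the choice of $x$.
\end{proof}

\subsection{Bounded rank}

We use the following results of Larsen and Pink \cite[Theorem~0.5 and Section~3]{LP}.
Let $\bG$ be a simple algebraic group of adjoint type over $\bar\F_p$.
There is a $\bG$-module $M$, of dimension bounded in terms of the rank of $\bG$, with two properties.
\begin{enumerate}
\item If a finite subgroup $H \le \bG$ has the same invariant subspaces in $M$ as $\bG$, then $(\bG^\tau)' \le H \le \bG^\tau$ for some Steinberg endomorphism $\tau$, and $(\bG^\tau)'$ is simple.
\item If $|\bG^\tau|$ is large enough in terms of the rank, then $(\bG^\tau)'$ has the same invariant subspaces in $M$ as $\bG$.
\end{enumerate}

\begin{proposition}\label{prop:bounded}
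Let $G$ be simple of Lie type of rank $r$, with $|G|$ large enough in terms of $r$.
We can achieve that $H_B$ is a certificate at a cost bounded in terms of $r$.
\end{proposition}
\begin{proof}
Write $G = (\bG^\sigma)'$.
By (2) and Corollary~\ref{cor:lattice} we can achieve that (1) applies to $H_B$, and hence to all its overgroups in $G$.
Then every member of $\cS(H_B)$ is a simple group $(\bG^\tau)'$ containing $S_0 = H_B^{(\infty)}$.
The index of $S_0$ in $H_B$ is bounded in terms of $r$.
So by adjoining boundedly many further elements, each of which at least doubles $|H_B|$, we may assume that \eqref{eq:index} holds throughout $\cS(H_B)$.

Every Steinberg endomorphism has the form $\tau = \alpha\psi^a$, where $\alpha$ is an algebraic automorphism, $a \ge 1$, and $\psi$ is the standard Frobenius map, or its square root in the cases where Suzuki or Ree groups occur \cite[Sections~1.15 and~2.2]{GLS}.
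Moreover $|(\bG^\tau)'| \ge 2^a$.
If two such maps have the same $a$ and fix $S_0$ pointwise, they differ by an algebraic automorphism centralizing $S_0$.
There are at most $6$ of these, because $C_\bG(S_0) = 1$ \cite[Theorem~2.2.6]{GLS}.
Thus the left side of \eqref{eq:cert} is at most $6\log_2|S|$, and \eqref{eq:index} finishes the proof.
\end{proof}

\subsection{Ample subgroups}

In this subsection and the next, $K = \bar\F_p$, $V = K^n$, and $n$ exceeds a large absolute constant.
Call a subgroup of $\GL(V)$ \emph{natural} if it is conjugate to one of
\[
  \SL_n(q), \quad \SU_n(\sqrt q), \quad \Sp_n(q), \quad \Omega^\varepsilon_n(q)
\]
in its usual embedding in $\GL_n(q)$, where $q$ is a power of $p$, and $n$ is even in the last case if $p=2$. We call $\F_q$ its \emph{field}.
Assume $G$ is natural.
Let $Z$ be the group of scalar matrices, and let bars denote images in $\PGL(V)$.

Call a finite group $H \le \GL(V)$ \emph{ample} if every subspace of $\End(V)$ that is invariant under conjugation by $H$ and has dimension less than $n^2/3$ consists of scalars.
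Finite overgroups of ample groups are ample.

\begin{lemma}\label{lem:ample}
At cost $O(\log n)$ we can achieve that $H_B$ is ample.
\end{lemma}
\begin{proof}
The composition factors of the $G$-module $\End(V) = V \otimes V^*$ are well known (see \cite[Section~5.4]{KL} and \cite{Lue}).
There are at most seven. Each one is trivial, or has dimension at least $n(n-1)/2-2$, or is the Frobenius twist $V^{(2)}$. The last case occurs only if $p=2$ and $G$ is symplectic or orthogonal.
By Corollary~\ref{cor:lattice} it is therefore enough to show that $G$ is ample.

If it is not, there is a submodule $Y$ containing the scalars $K$ such that $Y/K$ is trivial of dimension one or isomorphic to $V^{(2)}$.
A perfect group that fixes $a \in Y$ modulo scalars centralizes $a$, because $g \mapsto gag^{-1}-a$ is then a homomorphism to $K$.
So Schur's lemma rules out the first case.

In the second case let $f$ be the invariant alternating form.
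Let $0 \ne v \in \F_q^n$, and let $a \in Y$ map to the vector of $V^{(2)}$ corresponding to $v$.
Let $U$ be any $f$-nondegenerate plane that is defined over $\F_q$ and contains $v$.
The subgroup $\Sp(U^\perp)$ or $\Omega(U^\perp)$ of $G$ is perfect, trivial on $U$, and absolutely irreducible on $U^\perp$.
It centralizes $a$, so $a$ preserves $U$ and acts as a scalar on $U^\perp$.
Any two of the spaces $U^\perp$ meet nontrivially, so this scalar is independent of $U$, and we subtract it from $a$.
Now the image of $a$ lies in every $U$ and its kernel contains every $U^\perp$.
Hence $a$ is a nonzero multiple of $v \otimes f(\cdot,v)$.
As $v$ varies these maps span a space of dimension $n(n+1)/2$, whereas $\dim Y = n+1$. This is a contradiction.
\end{proof}

The next proposition plays the role that Kantor's classification of groups generated by transvections plays in \cite{Ebe}.

\begin{proposition}\label{prop:types}
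Let $H$ be ample. Then $\bar H$ has a unique minimal normal subgroup $\bar N$, and one of the following holds:
\begin{enumerate}[(a)]
\item $\bar N$ is elementary abelian of order $n^2$ and self-centralizing in $\PGL(V)$;
\item $\bar H \cong A_m$ or $S_m$, where $m \in \{n+1,n+2\}$;
\item $\bar H$ is almost simple of Lie type in characteristic other than $p$;
\item $H^{(\infty)}$ is natural.
\end{enumerate}
In cases (a) and (c) we have $\log|\bar H| = O(\log^2 n)$.
\end{proposition}
\begin{proof}
The group $H$ is irreducible, since a proper nonzero invariant subspace $U$ would give an invariant subspace $\Hom(V/U,U)$ of dimension at most $n^2/4$.

Let $\bar N$ be a minimal normal subgroup of $\bar H$ and let $N$ be its preimage in $H$.
By Clifford's theorem $K[N]$ is semisimple.
Its centre is $H$-invariant and has dimension at most $n$, so it is $K$.
Thus $K[N]$ and its commutant are matrix algebras of degrees $a>1$ and $b$, where $ab = n$.
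Both are $H$-invariant and one has dimension at most $n$, so $b=1$.
Hence $N$ is irreducible and $|\bar N| \ge n^2$.

Suppose $\bar N$ is abelian.
By Schur's lemma the commutator pairing on $\bar N$ is nondegenerate.
So representatives of the elements of $\bar N$ are eigenvectors for the conjugation action of $N$, with distinct characters, and they span $\End(V)$.
Therefore $|\bar N| = n^2$, and every common eigenvector is a multiple of an element of $N$.
This gives (a), and the uniqueness of $\bar N$ follows.
Also $|\bar H| \le n^2|\Aut\bar N| \le n^{O(\log n)}$.

Now suppose $\bar N \cong T^j$ with $T$ nonabelian simple.
Then $N'$ is a central product of $j$ quasisimple groups, which $H$ permutes transitively, and $V$ is a corresponding tensor product.
These groups together span an invariant subspace of dimension at most $jn^{2/j}$, which is at most $n\log_2 n$ if $j \ge 2$.
So $j=1$ and $S = N'$ is quasisimple and irreducible.
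An element centralizing $\bar N$ centralizes the perfect group $S$, so it is scalar.
Hence $\bar H$ is almost simple with socle $T$, and $H^{(\infty)} = S$.
Since $|T| \ge n^2$, we can ignore the sporadic groups and the exceptional Schur multipliers.
If $T$ has Lie type in characteristic other than $p$ then (c) holds, and the bound on $|\bar H|$ follows from \eqref{eq:LS}.

\emph{Alternating case.}
Let $T = A_m$.
The preimages of the $3$-cycles span an invariant subspace of dimension at most $m^3/3$, so $n \le m^{3/2}$.
Faithful irreducible representations of the double cover of $A_m$ have degree exponential in $m$ \cite{AWag}, so $S \cong A_m$.
For large $m$, an irreducible $S_m$-module of dimension less than $m(m-5)/2$ has dimension $1$ or restricts to the fully deleted permutation module of $A_m$ \cite[Theorem~7]{Jam}.
As $V$ occurs in the restriction of an irreducible $S_m$-module of dimension at most $2n$, we get (b).

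\emph{Defining characteristic case.}
Here $S$ is a quotient of $\bS^\sigma$, where $\bS$ is a simply connected simple algebraic group over $K$, of rank $r$ say.
By Steinberg's theorems \cite{Ste} (see also \cite[Section~5.4]{KL}),
\[
  V \cong V_0 \otimes V_1^{(p)} \otimes \dots \otimes V_{f-1}^{(p^{f-1})},
\]
where $p^f$ is the field parameter of $T$ and the $V_i$ are restricted irreducible $\bS$-modules, with highest weights supported on the short simple roots in the Suzuki and Ree cases.
The $V_i$ are uniquely determined, and at most $\log_2 n$ of them are nontrivial.

The group $\bar H/T$ embeds in the stabilizer of the isomorphism class of $V$ in $\Out T$.
Diagonal and field automorphisms generate a subgroup of $\Out T$ of index at most $6$.
There are $O(r)$ diagonal ones, and they fix $V$.
The field automorphisms act on the set of nontrivial positions $i \in \mathbf Z/f\mathbf Z$ by translation, and at most $3$ of them induce any given translation.
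At most $\log_2 n$ translations preserve this set.
Hence $|\bar H : T| = O(r\log n)$.

Choose a nontrivial $V_i$.
The Lie algebra of $\bS$ acts irreducibly on $V_i$, so its image in $\End(V_i)$ is an $\bS$-invariant subspace of dimension $O(r^2)$ that contains a nonscalar matrix.
Twisting it and tensoring with the identity on the other factors, we get such a subspace of $\End(V)$.
The sum of its $H$-conjugates has dimension $O(r^3\log n)$, so $n^2 = O(r^3\log n)$.
Thus $T$ is classical, with natural module of dimension $d > r \ge n^{3/5}$.
For large $d$, a nontrivial irreducible module of dimension less than $d(d-1)/2-2$ is the natural module up to an automorphism \cite[Proposition~5.4.11]{KL}.
This applies to $V$, so (d) holds.
\end{proof}

\subsection{Small subgroups}

It remains to get out of cases (a)--(c).
Merely doubling the order at each step would be too slow.

\begin{proposition}\label{prop:classical}
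At cost $O(\log n)$ we can achieve that $H_B$ is a certificate.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:ample} we may start with an ample group $H_0 = H_B$.
Given $H_i$, let $\bar N_i$ be the minimal normal subgroup of $\bar H_i$.
If $H_i$ is not of type (d), then $\bar N_i$ is a proper nontrivial subgroup of the simple group $\bar G$.
In that case we adjoin to $B$ an element of $\cP(B)$ whose image does not normalize $\bar N_i$, and call the new group $H_{i+1}$.
Then $\bar N_{i+1} \ne \bar N_i$ and $|\bar H_{i+1}| > |\bar H_i|$.
We bound the number of terms of each type in this sequence.

At most four terms have type (b), since only four orders are possible.

Two consecutive terms cannot both have type (a).
If they did, $\bar N_i$ and $\bar N_{i+1}$ would have the same prime-power order $n^2$, and the first would normalize the second.
Then $C_{\bar N_{i+1}}(\bar N_i)$ would be nontrivial.
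This group is normalized by $\bar H_i$, and it lies in $\bar N_i$ because $\bar N_i$ is self-centralizing.
By minimality it would equal $\bar N_i$, giving $\bar N_i = \bar N_{i+1}$.

Suppose $H_i$ has type (c), where $i \ge 1$.
Then $\bar H_{i-1}$ does not contain $\bar N_i$, for otherwise $\bar N_i$ would be its minimal normal subgroup.
Hence $|\bar H_i : \bar H_{i-1}| \ge P(\bar N_i)$.
Writing $h_i = \log|\bar H_i|$, we get $h_i - h_{i-1} \ge c\sqrt{h_i}$ from \eqref{eq:LS}, and so
\[
  \sqrt{h_i} - \sqrt{h_{i-1}} \ge c/2.
\]
The sequence $(h_i)$ increases, and $\sqrt{h_i} = O(\log n)$ at terms of type (c). So there are $O(\log n)$ such terms.

Thus after $O(\log n)$ steps $S_0 = H_B^{(\infty)}$ is natural.
Now $|\bar S_0| \ge 2^{n^2/3}$, which is too large for types (a)--(c).
So every member of $\cS(H_B)$ is a natural group containing $S_0$.

Let us count the natural groups $S' \ge S_0$ with a given field $L$.
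The $L$-span of $S'$ is a conjugate of $M_n(L)$.
It equals the $L$-span of $S_0$, since $S_0$ is absolutely irreducible, so it does not depend on $S'$, and we may take it to be $M_n(L)$.
Then $S'$ is $\SL_n(L)$ or is determined by an $S_0$-invariant form on $L^n$ that is hermitian, bilinear, or quadratic.
By absolute irreducibility there is at most one form of each kind up to scalars.
(In characteristic $2$, two invariant quadratic forms with the same polarization differ by the square of an invariant linear form, which is zero.)
So there are at most four groups $S'$ for each $L$.
If $|S'| \le |S|$ then $|L| \le |S|$, which leaves at most $\log_2|S|$ choices of $L$.
Hence \eqref{eq:cert} follows from \eqref{eq:index}.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm:simple}
Let $\phi : E \to T$ be an epimorphism onto a nonabelian finite simple group of rank $r$.
At cost $O(\log(r+1))$ we can achieve that $\phi(E_B) = T$.
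\end{theorem}
\begin{proof}
Suppose $T$ is classical of sufficiently large dimension, so that $T = \bar G$ with $G$ natural.
Since $E$ is free, $\phi$ lifts to a homomorphism $E \to G$, which is onto because $G$ is quasisimple.
Now apply Propositions~\ref{prop:classical} and~\ref{prop:recycle}.
The other groups of Lie type have bounded rank, and Propositions~\ref{prop:bounded} and~\ref{prop:recycle} deal with all but finitely many of them.

Suppose $T = A_n$ with $n \ge 8$, and let $M$ be the complex permutation module on $6$-tuples of distinct points.
Its length is at most the number of orbits of $T$ on pairs of such tuples, which is bounded.
By Corollary~\ref{cor:lattice}, at cost $O(\log n)$ the group $\phi(E_B)$ has the same invariant subspaces in $M$ as $T$.
Considering the indicator function of an orbit, we see that $\phi(E_B)$ is $6$-transitive.
By the classification it contains $A_n$ (see \cite{Cam}).

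Only finitely many groups remain. For these we enlarge $\phi(E_B)$ one element at a time, at cost at most $\log_2|T|$.
\end{proof}

\section{Connecting the graph}

We first pass from simple groups to chief factors.
The new obstructions are diagonal subgroups. Like subfield subgroups they can form long chains, and again we reuse a single generator.

\begin{proposition}\label{prop:chief}
Let $\pi : F \to G$ be an epimorphism onto a finite group, and let $N = T_1 \times \dots \times T_m$ be a minimal normal subgroup of $G$, where $T_i \cong T$ is nonabelian simple of rank $r$.
There is some $t = O(\log(r+1))$ such that any partial basis $A$ of corank at least $t$ with $\gen{\pi(A)}N = G$ lies in a partial basis $B$ with $|B \sm A| \le t$ and $\gen{\pi(B)} = G$.
\end{proposition}
\begin{proof}
Let $E = \pi^{-1}(T_1 \times C_G(T_1))$ and let $\phi : E \to T_1$ be the projection.
Since $E \ge \pi^{-1}(N)$, the set $A$ is admissible.
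By Theorem~\ref{thm:simple} we can extend it to a set $B$ such that elements of $R = \gen{\pi(B)}$ induce every inner automorphism of $T_1$.

Let $R \le H \le G$.
The projection of $H \cap N$ to $T_1$ is normal in $T_1$, and $H$ permutes the $T_i$ transitively.
So $H \cap N$ is trivial or projects onto every $T_i$.
As $|H| = |G/N|\,|H \cap N|$, we may assume $R \cap N \ne 1$ after adjoining at most one element to $B$.

A subdirect subgroup of $T^m$ is a direct product of full diagonal subgroups \cite[p.~328]{Sco}.
We may therefore identify $N$ with the group of functions $\{1,\dots,m\} \to T$ in such a way that $R \cap N$ consists of the functions constant on the parts of some partition $\cQ_R$.
Then for every $H \ge R$ the group $H \cap N$ consists of the functions constant on the parts of a partition $\cQ_H$.
This partition is $G$-invariant, since $HN = G$, and it determines $H = R(H \cap N)$.
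Let $b(H)$ be its number of parts.
For $g,g' \in N$, the group $\gen{R,g,g'} \cap N$ is generated by $\gen{R,g} \cap N$ and $\gen{R,g'} \cap N$.
Its partition is thus the common refinement of theirs, and
\begin{equation}\label{eq:parts}
  b(\gen{R,g,g'}) \le b(\gen{R,g})\, b(\gen{R,g'}).
\end{equation}

From now on take $E = \pi^{-1}(N)$, for which $B$ is also admissible.
Choose $x \in \cP(B)$ so that $L = \gen{R,\pi(x)}$ has $b = b(L)$ as large as possible.
We claim that $L = G$.
If not, choose $y \in \cP(B+x)$ with $g = \pi(y) \notin L$, and let $L' = \gen{L,g}$.
By \eqref{eq:parts} and maximality, $b < b(L') \le b^2$. In particular $b \ge 2$.

Let $u \in L \cap N$ be uniformly random, and put $H = \gen{R,gu} \le L'$.
If $\cQ_H$ does not refine $\cQ_L$, then by transitivity some point $i$ lies in the same part as $1$ for $\cQ_H$ but not for $\cQ_L$.
This condition depends only on the part of $\cQ_{L'}$ containing $i$, so there are at most $b^2$ events to consider.
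Fix one of them. Since $\cQ_H$ is $G$-invariant and $gu \in H \cap N$, it implies
\[
  g(\gamma 1)\,u(\gamma 1) = g(\gamma i)\,u(\gamma i) \qquad (\gamma \in G).
\]
The values of $u$ on the $b$ parts of $\cQ_L$ are independent and uniform, and each equation links the values on two different parts.
The resulting graph on the parts has no isolated vertex, so it contains a forest with at least $b/2$ edges.
The event therefore has probability at most $|T|^{-b/2}$.

As $b^2\,60^{-b/2} < 1$, there is some $u$ for which $\cQ_H$ refines $\cQ_L$.
For this $u$ we have $L \le H$, and hence $H = L'$.
Write $u = \pi(\tilde u)$ with $\tilde u \in E_{B+x}$.
Then $y\tilde u \in \cP(B)$ and $\gen{R,\pi(y\tilde u)} = L'$, contrary to the maximality of $b$.
So $B+x$ is the required partial basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t = O(\log(r+1))$ be a positive integer that serves in Proposition~\ref{prop:chief} for all simple groups of rank at most $r$.
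We show by induction on $|G|$ that if $a_1,\dots,a_d$ generate $G$ and $k \ge d+t+2$, then every generating $k$-tuple is Nielsen equivalent to
\[
  (a_1,\dots,a_d,1,\dots,1).
\]

This is clear if $G = 1$. Otherwise let $N$ be a minimal normal subgroup.
Applying the inductive hypothesis to $G/N$ and lifting the moves, we may assume that our tuple $(g_1,\dots,g_k)$ has $g_i \in a_iN$ for $i \le d$.
Next, without changing $g_1,\dots,g_d$, we can arrange that the first $d+t$ entries generate $G$.
If $N$ is nonabelian this is Proposition~\ref{prop:chief}.
If $N$ is abelian then $\gen{g_1,\dots,g_d}$ is $G$ or a maximal subgroup, so one further entry is enough.

We can now change the last two entries at will.
We make them a generating pair $v,v'$ for a simple direct factor of $N$.
The conjugates of this factor under any supplement to $N$ generate $N$, so
\[
  \gen{h_1,\dots,h_d,v,v'} = G \qquad \text{whenever } h_i \in a_iN \text{ for all } i.
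\]
Hence the entry in position $d+1$ can be changed at will, and this remains so when we alter $g_i$ within its coset.
For $i = 1,\dots,d$ in turn, set this entry to $g_i^{-1}a_i$ and multiply $g_i$ by it.
The first $d$ entries become $a_1,\dots,a_d$, and then all the others can be changed to $1$.
This completes the induction.

Finally, the moves defining $\Gamma_k(G)$ generate a subgroup of index $2$ in $\Aut(F_k)$.
Inversion of the last generator lies outside this subgroup and fixes $(a_1,\dots,a_d,1,\dots,1)$.
So the subgroup is transitive as well, and $\Gamma_k(G)$ is connected.
\end{proof}

\end{document}
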